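\documentclass[12pt]{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Rectangular sums of multiple Fourier series]{Rectangular
sums of multiple Fourier series: The critical power of the
logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B05; Secondary 42B25, 42A20}

\keywords{Multiple Fourier series, convergence almost everywhere,
Weyl multipliers, modulus of continuity.}


\begin{abstract}
We study the maximum of the rectangular partial sums of order at
most $N$ of a Fourier series on $\mathbb T^d$, $d\geq2$. We show
that the norm of this maximal operator on $L^p$, $1<p<\infty$, is
$(\log N)^{[d/2]}$ up to a power of $\log\log N$. This determines
the critical exponent of logarithmic Weyl multipliers in odd
dimensions. We also prove that a double Fourier series converges
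over rectangles almost everywhere if the modulus of continuity of
the function is $o(1/\log(1/\delta))$. This condition is best
possible.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $f$ be an integrable function on
$\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d$ with Fourier
coefficients $\widehat f(k)$. Each vector $\nu$ with non-negative
integer coordinates defines a rectangular partial sum
$$
S_\nu f(x)=\sum_{|k_1|\leq\nu_1,\ldots,|k_d|\leq\nu_d}
\widehat f(k)e^{i(k,x)}.
$$
The Fourier series \textit{converges over rectangles} at $x$ if
$S_\nu f(x)$ has a limit as $\min_a\nu_a\to\infty$. Put
$$
S_N^*f=\max_{\nu_1,\ldots,\nu_d\leq N}|S_\nu f|,
$$
and let $\|S_N^*\|_p$ be the norm of this operator on
$L^p(\mathbb T^d)$. By $\omega(f,\delta)$ and $\omega_p(f,\delta)$
we denote the uniform and the $L^p$ moduli of continuity.
Throughout, $m=[d/2]$ is the integer part of $d/2$.

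For $d=1$ and $1<p<\infty$, the norms $\|S_N^*\|_p$ are bounded,
by the theorem of Carleson \cite{Ca} and Hunt \cite{Hu}.
Fefferman \cite{F1} discovered that this fails for $d=2$. His
example is the function $f_\lambda(x,y)=e^{i\lambda xy}$,
$0\leq x,y<2\pi$. For all large $\lambda$ and every
$(x,y)\in[1,2]^2$ there is a $\nu$ such that
\begin{equation}\label{e1}
|S_\nu f_\lambda(x,y)|\geq c\log\lambda,\qquad
\lambda/2\leq\nu_1,\nu_2\leq3\lambda.
\end{equation}
The product of $m$ such functions of separate pairs of variables
shows that $\|S_N^*\|_p\gtrsim(\log N)^m$. Bakhbukh and Nikishin
\cite{BN} (for $d=2$) and Bakhvalov \cite{Ba} (for all even $d$)
constructed continuous functions with
$\omega(f,\delta)=O((\log1/\delta)^{-d/2})$ whose series diverge
over rectangles on sets of positive measure.

In the other direction, the Kolmogorov--Seliverstov--Plessner
method gives $\|S_N^*\|_2\lesssim(\log N)^{d/2}$. It also gives
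convergence almost everywhere whenever
\begin{equation}\label{e2}
\sum_k|\widehat f(k)|^2\log^\alpha(2+|k|)<\infty
\end{equation}
with $\alpha=d$; one says that $\log^d(2+|k|)$ is a \textit{Weyl
multiplier}. This goes back to Kaczmarz \cite{Ka}, who treated
$d=2$; see the survey \cite{Dy}. Sj\"olin \cite{Sj} applied the
Carleson--Hunt theorem in one of the variables, an argument which
yields $\|S_N^*\|_p\lesssim(\log N)^{d-1}$ for $1<p<\infty$.
Nikishin \cite{Ni} showed that the Weyl multiplier found by
Sj\"olin for $d=2$ is exact.

These results leave two gaps, which to our knowledge have remained
open. The first concerns odd $d$, where the known exponents do not
match. For triple series, $\|S_N^*\|_2$ was only known to lie
between $\log N$ and $(\log N)^{3/2}$, and the critical $\alpha$ in
\eqref{e2} between $2$ and $3$. The second concerns $d=2$.
Oskolkov \cite{Os} proved in 1974 that the condition
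$$
\omega(f,\delta)=o\Big(\frac1{\log(1/\delta)\,
\log\log\log(1/\delta)}\Big)
$$
ensures convergence almost everywhere. It differs from the example
of \cite{BN} by the triple logarithm.

In this paper we show that the true exponent is $[d/2]$ for every
$d\geq2$ and $1<p<\infty$, and that the triple logarithm in
Oskolkov's theorem can be removed. For $d=2$ the resulting
condition is exact. For $d\geq3$ we determine the power of the
logarithm, but a factor involving iterated logarithms remains
undetermined.

One step of our proof resembles Lebedev's method of concentration of large
values of the Fourier transform, in the form used in \cite{Le}. He
bounds $\sum_k|\widehat{e^{i\lambda\varphi}}(k)|$ from below, for
$\varphi(x,y)=(a(x),b(y))$, by the covering number of the set of
local frequencies $\lambda a(x)$. The point is that the Fourier
transforms of all the localizations of a function have a common
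majorant, so large values at many different frequencies force a
large norm. Our estimate runs in the reverse direction, with the $L^2$
norm. Let $\xi(x)$ be the frequency at which the partial sums at
$x$ are largest. Then a box contributes significantly only if, on a
part of it, $\xi$ has a small covering number.

The new observation is that this smallness can be tested for one
coordinate of $\xi$ and one coordinate direction at a time. The
relevant shapes of boxes are therefore described by conditions on
\emph{pairs} of side lengths. A set described in this way has only
$O((\log N)^{[d/2]})$ corners.

Several auxiliary ideas are borrowed. Sorting boxes by the density
of the set where $\xi$ lies in a given cell comes from Fefferman's
proof of Carleson's theorem \cite{F2}. Lemma~\ref{l2} is a
standard kind of estimate (compare \cite{KL}). Lemma~\ref{l3} is
akin to the bound for the complexity of a union of cubes in
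\cite{BS}. The summation over monotone paths in Section~\ref{s4} is
familiar from last-passage percolation.

\section{Statement of the theorems. Corollaries on convergence
almost everywhere}\label{s2}

The relation $X\lesssim Y$ means that $X\leq CY$. Unless a
particular function is being discussed, $C$ depends only on $d$
and $p$.

\begin{theorem}\label{t1}
Let $d\geq2$ and $1<p<\infty$. Then, for $N\geq16$,
$$
(\log N)^{[d/2]}\lesssim\|S_N^*\|_p\lesssim
(\log N)^{[d/2]}(\log\log N)^d.
$$
\end{theorem}

\begin{theorem}\label{t2}
Let $f\in C(\mathbb T^2)$ and
$\omega(f,\delta)=o(1/\log(1/\delta))$ as $\delta\to0$. Then the
Fourier series of $f$ converges over rectangles to $f$ almost
everywhere.
\end{theorem}

By \cite{BN}, one cannot replace $o$ by $O$ here. The analogous
statement in odd dimensions is false.

\begin{theorem}\label{t3}
Let $d=2m+1\geq3$. There is a function $f\in C(\mathbb T^d)$ with
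$$
\omega(f,\delta)=O\Big(\frac1{(\log1/\delta)^m\,
\log\log\log(1/\delta)}\Big)
$$
whose Fourier series diverges over rectangles on a set of positive
measure.
\end{theorem}

The lower bound in Theorem~\ref{t1} was explained in the
Introduction. The upper bound is proved in Section~\ref{s3}, and
the other two theorems in Section~\ref{s4}. First we draw two
consequences.

\begin{corollary}\label{c1}
Let $d\geq2$, $1<p<\infty$ and $f\in L^p(\mathbb T^d)$. If
$\omega_p(f,\delta)=O((\log1/\delta)^{-\beta})$ for some
$\beta>[d/2]$, then the Fourier series of $f$ converges over
rectangles almost everywhere. For $\beta=[d/2]$ this is false, even
with the uniform modulus of continuity.
\end{corollary}

\begin{corollary}\label{c2}
Let $d\geq2$. Condition \eqref{e2} implies convergence over
rectangles almost everywhere if $\alpha>2[d/2]$, and does not imply
it if $\alpha<2[d/2]$.
\end{corollary}

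To verify these, let $V_N$ be the de la Vall\'ee Poussin mean in
all variables. It has degree at most $2N$, preserves the
coefficients with $\max_a|k_a|\leq N$, and satisfies
$\|f-V_Nf\|_p\lesssim\omega_p(f,1/N)$. Put $N_l=2^{2^l}$ and
$f_l=V_{N_{l+1}}f-V_{N_l}f$. The hypothesis of Corollary~\ref{c1}
gives $\|f_l\|_p\lesssim2^{-\beta l}$. So does \eqref{e2}, with
$p=2$ and $\beta=\alpha/2$. By Theorem~\ref{t1},
$$
\big\|\sup_\nu|S_\nu f_l|\big\|_p\lesssim2^{(m-\beta)l}l^d.
$$
For $\beta>m$ these numbers are summable. Hence
$\sup_\nu|S_\nu(f-V_{N_l}f)|\to0$ in $L^p$. Since $V_{N_l}f$ is a
polynomial, convergence almost everywhere follows.

The negative assertions follow from \cite{BN,Ba} for even $d$ and
from Theorem~\ref{t3} for odd $d$. Indeed, if
$\omega(f,\delta)=O((\log1/\delta)^{-m})$, then
$\sum_{|k|>N}|\widehat f(k)|^2\lesssim(\log N)^{-2m}$, so \eqref{e2}
holds for all $\alpha<2m$.

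\section{Proof of Theorem 1}\label{s3}

We pass to $\mathbb R^d$. Fix an even function
$\chi\in C^\infty(\mathbb R)$ with $0\leq\chi\leq1$, equal to $1$
on $[-1/2,1/2]$ and to $0$ outside $(-1,1)$. Let $n\geq2$, and set
$$
h_r(u)=\frac{\chi(2^ru)-\chi(2^{r+1}u)}u,\qquad
H_r=\sum_{s=r}^nh_s.
$$
We have $h_r(u)=2^rh_0(2^ru)$ and $uh_r(u)\geq0$. Both $h_r$ and
$H_r$ vanish for $|u|\geq2^{-r}$. If $K$ is a sum of consecutive
functions $h_r$, then $uK(u)$ is a difference of two dilates of
$\chi$. Consequently,
\begin{equation}\label{e3}
|K(u)|\leq|u|^{-1},\qquad|K'(u)|\lesssim u^{-2},\qquad
\|\widehat K\|_\infty\leq\operatorname{Var}\widehat K\lesssim1,
\end{equation}
where $\widehat K(\zeta)=\int K(u)e^{-i\zeta u}du$ and
$\operatorname{Var}$ is the total variation.

Write $[n]=\{1,\ldots,n\}$, and order $[n]^d$ coordinatewise. For
$j\in[n]^d$ and $u\in\mathbb R^d$ let
$$
h_j(u)=\prod_ah_{j_a}(u_a),\qquad
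H_j(u)=\prod_aH_{j_a}(u_a)=\sum_{l\geq j}h_l(u).
$$
Put $H=H_{(1,\ldots,1)}$. Then $|H_j|\leq|H|$ and
$\|H\|_1\lesssim n^d$. For a kernel $K$ and $\xi\in\mathbb R^d$ we
write
$$
K^\xi f(x)=\int f(x-u)K(u)e^{i(\xi,u)}du,
$$
and we define $\mathcal C_nf=\sup_\xi|H^\xi f|$.

For $|u|\leq\pi$ and an integer $0\leq\nu\leq2^n$, the Dirichlet
kernel satisfies
$$
\Big|\frac{\sin(\nu+\frac12)u}{2\pi\sin(u/2)}-
\frac1\pi H_1(u)\sin(\nu+\tfrac12)u\Big|\leq\kappa(u),
$$
where $\kappa=C(1_{[-\pi,\pi]}+2^n1_{[-2^{-n},2^{-n}]})$, so that
$\|\kappa\|_1\lesssim1$. Given a function $f$ on $\mathbb T^d$,
extend it periodically and cut it off outside $[-2\pi,2\pi]^d$.
Multiplying out the product of Dirichlet kernels, we obtain on
$[-\pi,\pi]^d$
\begin{equation}\label{e4}
S_{2^n}^*f\lesssim\sum_{A\subseteq\{1,\ldots,d\}}
\kappa_A\big(\mathcal C_n^Af\big).
\end{equation}
Here $\mathcal C_n^A$ is the operator $\mathcal C_n$ acting in the
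variables $x_a$, $a\in A$, and $\kappa_A$ is convolution with
$\kappa$ in each remaining variable. If $A$ has at most one
element, the corresponding term has norm $\lesssim n$ on every
$L^p$, including $L^\infty$. It is therefore enough to prove, for
all $d\geq2$, that
\begin{equation}\label{e5}
\|\mathcal C_nf\|_{L^p(\mathbb R^d)}\lesssim
n^m(\log n)^d\|f\|_{L^p(\mathbb R^d)}.
\end{equation}

Dyadic intervals are taken half-open. A \textit{box of type} $j$ is
a product of dyadic intervals of lengths
$2^{-j_1},\ldots,2^{-j_d}$. A \textit{cell of type} $j$ is a
product of dyadic intervals of lengths $2^{j_1},\ldots,2^{j_d}$. By
$3R$ we denote the box concentric with $R$ and three times as
large, and by $|Y|$ the measure of a set $Y$. Put
$\theta=\min(1/p,1-1/p)$.

The first lemma is an $L^2$ analogue of the majorization argument
of~\cite{Le}.

\begin{lemma}\label{l1}
Let $Y\subseteq\mathbb R^d$ be a Borel set and
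$\xi\colon Y\to\mathbb R^d$ a Borel mapping. Suppose that
$$
|\{x\in Y\cap R:\xi(x)\in Q\}|\leq\gamma|R|
$$
for every box $R$ and every cell $Q$ of type $j$. Then
$$
\|h_j^{\xi(x)}f(x)\|_{L^p(Y)}\lesssim\gamma^\theta\|f\|_p.
$$
\end{lemma}

\begin{proof}
The operator is linear and is dominated by convolution with
$|h_j|$. It is thus bounded on $L^1$ and $L^\infty$, and by
interpolation we may take $p=2$. After a dilation of each
coordinate we may assume that $j=0$, so boxes and cells are unit
cubes.

Fix $R$ and let $g=f1_{3R}$. For $x\in R$, the number
$|h_0^\xi f(x)|$ is the modulus of the Fourier transform of
$g\,h_0(x-\cdot)$ at the point $\xi$. Hence
$$
|h_0^\xi f(x)|\lesssim\sigma(\xi),\qquad
\sigma=|\widehat g|*(1+|\cdot|)^{-d-1}.
$$
The majorant $\sigma$ does not depend on $x$, and its values on any
unit cube are comparable. Therefore
$$
\int_{Y\cap R}|h_0^{\xi(x)}f(x)|^2dx\lesssim
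\gamma\sum_Q\sup_Q\sigma^2\lesssim\gamma\|\sigma\|_2^2
\lesssim\gamma\|g\|_2^2.
$$
Summation over $R$ finishes the argument.
\end{proof}

\begin{lemma}\label{l2}
Let $M\geq8$ and $j(1),\ldots,j(M)\in[n]^d$. If
$|g_1|,\ldots,|g_M|\leq|f|$, then
$$
\big\|\max_r|H_{j(r)}*g_r|\big\|_p\lesssim(\log M)^d\|f\|_p.
$$
\end{lemma}

\begin{proof}
We use the vector-valued Calder\'on--Zygmund theorem
\cite[Sec.~5.6]{Gr}. If kernels $K_r$ on $\mathbb R$ satisfy the
bounds \eqref{e3} uniformly, then for $q\geq2$
$$
\Big\|\Big(\sum_r|K_r*g_r|^q\Big)^{1/q}\Big\|_p\leq
C_p\,q\Big\|\Big(\sum_r|g_r|^q\Big)^{1/q}\Big\|_p.
$$
Apply this in each of the $d$ variables in turn, with $q=\log M$.
For this $q$, the $l^q$ and $l^\infty$ norms of an $M$-tuple differ
by a factor of at most $e$.
\end{proof}

A subset of $[n]^2$ or $[n]^d$ is called \textit{increasing} if,
with any point, it contains all larger ones. We call
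$U\subseteq[n]^d$ a \textit{staircase} if there are increasing sets
$U_{ab}\subseteq[n]^2$, $1\leq a,b\leq d$, such that
\begin{equation}\label{e6}
U=\{j:(j_a,j_b)\in U_{ab}\ \text{for all }a,b\}.
\end{equation}
The case $a=b$ is included. Every staircase is increasing. The next
lemma is the source of the exponent $[d/2]$.

\begin{lemma}\label{l3}
For every staircase $U$ there are integers $\mu(j)$, $j\in U$, such
that
$$
\sum_{j\in U}h_j=\sum_{j\in U}\mu(j)H_j,\qquad
\sum_{j\in U}|\mu(j)|\lesssim n^m.
$$
\end{lemma}

\begin{proof}
Regard points with a zero coordinate as lying outside $U$, and put
$$
\mu(j)=\sum_{\varepsilon\in\{0,1\}^d}
(-1)^{\varepsilon_1+\ldots+\varepsilon_d}1_U(j-\varepsilon),
\qquad j\in[n]^d.
$$
Then $|\mu|\leq2^d$, and $\mu$ vanishes outside $U$. By
telescoping, $1_U(l)=\sum_{j\leq l}\mu(j)$, which gives the
required identity. We must count the points where $\mu\neq0$.

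Let $\mu(j)\neq0$ and fix $a$. Pair the terms that differ only in
$\varepsilon_a$. We find an $\varepsilon$ with $\varepsilon_a=0$
such that $j-\varepsilon$ lies in $U$, but leaves $U$ when its
$a$th coordinate is decreased by $1$. So one of the following rules
holds:
\begin{itemize}
\item $j_a=1$;
\item $j_a$ is the least $r$ with $(r,r)\in U_{aa}$;
\item for some $b\neq a$, $j_a$ is the least $r$ with
$(r,j_b-\varepsilon_b)\in U_{ab}$;
\item for some $b\neq a$, $j_a$ is the least $r$ with
$(j_b-\varepsilon_b,r)\in U_{ba}$.
\end{itemize}
Counting the choices of $b$ and $\varepsilon_b$, there are fewer
than $4d$ rules for each $a$. Fix one rule for every $a$. The first
two kinds determine $j_a$. The last two express $j_a$ as a function
of $j_b$, and in that case we draw an arrow from $a$ to $b$.

The resulting graph on $\{1,\ldots,d\}$ has no loops, and at most
one arrow leaves each vertex. Its cycles are therefore disjoint and
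have at least two vertices each, so there are at most $m$ of them.
Following the arrows from any vertex, we either enter a cycle or
stop at a vertex whose coordinate is determined. Thus $j$ is
determined by one coordinate from each cycle. This leaves at most
$(4d)^dn^m$ points in all.
\end{proof}

We now attach a staircase to each point. This is the main step.

\begin{lemma}\label{l4}
Let $f$ be a bounded function with compact support, $G$ a bounded
Borel set, and $\xi\colon G\to\mathbb R^d$ a Borel mapping. There
exist a set $G'\subseteq G$ with $|G'|\geq|G|/2$, staircases
$U(x)$, and functions $F_1,F_2\geq0$ such that
$$
\|F_1\|_p\lesssim\|f\|_p,\qquad
\|F_2\|_p\lesssim(\log n)^d\|f\|_p,
$$
and, for all $x\in G'$,
$$
\sum_{j\notin U(x)}|h_j^{\xi(x)}f(x)|\leq F_1(x),\qquad
\max_{j\in U(x)}|H_j^{\xi(x)}f(x)|\leq F_2(x).
$$
\end{lemma}

\begin{proof}
Set
$$
\gamma=n^{-d/\theta},\qquad
\eta=\Big(\frac\gamma{2d^2n^{d+1}}\Big)^d.
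$$
For a dyadic interval $I$ let $G_{a,I}=\{x\in G:\xi_a(x)\in I\}$.
Let $E_{b,s}$ be the operator that averages over dyadic intervals
of length $2^{-s}$ in the $b$th variable, the other variables being
frozen. For $x\in G$, declare that $(r,s)\in U_{ab}(x)$ if
\begin{equation}\label{e7}
\max_{1\leq s'\leq s}\big(E_{b,s'}1_{G_{a,I}}\big)(x)\geq\gamma,
\end{equation}
where $I$ is the dyadic interval of length $2^r$ containing
$\xi_a(x)$. The left-hand side is non-decreasing in $r$ and in $s$.
Hence \eqref{e6} defines a staircase $U(x)$.

\textit{Step 1: indices outside the staircase.} Fix $j,a,b$, and
let $Y$ be the set of $x\in G$ with $(j_a,j_b)\notin U_{ab}(x)$.
Take a box $R$ of type $j$ and a dyadic interval $I$ of length
$2^{j_a}$. Consider a section of $R$ by a line parallel to the
$b$th axis. If it meets $Y\cap G_{a,I}$, then \eqref{e7} fails at a
point of it, and so $G_{a,I}$ occupies less than a fraction
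$\gamma$ of the section. By Fubini's theorem,
$$
|Y\cap G_{a,I}\cap R|\leq\gamma|R|.
$$
Thus Lemma~\ref{l1} applies to $Y$. Define
$F_1(x)=\sum_{j\notin U(x)}|h_j^{\xi(x)}f(x)|$ on $G$, and $F_1=0$
elsewhere. Summing over $j,a,b$, we get
$\|F_1\|_p\lesssim n^d\gamma^\theta\|f\|_p=\|f\|_p$.

\textit{Step 2: from lines to boxes.} For $j,a,R,I$ as above put
$$
X=X(j,a,R,I)=\{x\in R\cap G_{a,I}:j\in U(x)\}.
$$
Call $X$ \textit{light} if $|X|<\eta|R|$. Let $G'$ be obtained from
$G$ by removing all light sets. For each $b$, the set $X$ is
contained in
$$
X_b=\Big\{y\in R:\max_{1\leq s\leq j_b}
\big(E_{b,s}1_{G_{a,I}}\big)(y)\geq\gamma\Big\},
$$
which is a union of sections of $R$ parallel to the $b$th axis. The
Loomis--Whitney inequality \cite{LW} gives
$$
\Big(\frac{|X|}{|R|}\Big)^{d-1}\leq\prod_{b=1}^d\frac{|X_b|}{|R|}.
$$
So a light set satisfies
$$
|X|\leq\eta^{1/d}\sum_b|X_b|\leq
\frac{\eta^{1/d}}\gamma\sum_b\sum_{s=1}^n
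\int_RE_{b,s}1_{G_{a,I}}.
$$
The operators $E_{b,s}$ preserve integrals. Summing first over $R$
and $I$, and then over $j$ and $a$, we obtain
$$
|G\setminus G'|\leq d^2n^{d+1}\eta^{1/d}\gamma^{-1}|G|=|G|/2.
$$

For given $j,a,R$ the sets $X$ are disjoint, so at most $1/\eta$ of
them are not light. Consequently, the values $\xi(x)$ at the points
$x\in G'\cap R$ with $j\in U(x)$ are covered by at most $\eta^{-d}$
cells of type $j$.

\textit{Step 3: indices inside the staircase.} Divide each side of
these cells into $n^d$ equal parts. For every box $R$ of type $j$
we obtain points $\zeta(R,1),\ldots,\zeta(R,M_0)$, where
$M_0=[(n^d/\eta)^d]$, with the following property. If
$x\in G'\cap R$ and $j\in U(x)$, then one of these points $\zeta$
satisfies $|\xi_a(x)-\zeta_a|\leq2^{j_a}n^{-d}$ for all $a$. Since
$|u_a|\leq2^{-j_a}$ on the support of $H_j$,
\begin{equation}\label{e8}
|H_j^{\xi(x)}f(x)|\leq|H_j^\zeta f(x)|+d\,n^{-d}(|H|*|f|)(x).
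\end{equation}

Split the boxes of type $j$ into $3^d$ classes $\mathcal R$ so
that, within a class, the boxes $3R$ are disjoint. Put
$$
g_{j,\mathcal R,r}(y)=f(y)\sum_{R\in\mathcal R}
1_{3R}(y)e^{-i(\zeta(R,r),y)}.
$$
Then $|g_{j,\mathcal R,r}|\leq|f|$, and for $x\in R\in\mathcal R$
we have
$$
|H_j^{\zeta(R,r)}f(x)|=|H_j*g_{j,\mathcal R,r}(x)|.
$$
In view of \eqref{e8}, we may take
$$
F_2=\max_{j,\mathcal R,r}|H_j*g_{j,\mathcal R,r}|
+d\,n^{-d}\,|H|*|f|.
$$
The maximum is over $M=(3n)^dM_0$ functions, and
$\log M\lesssim\log n$. Lemma~\ref{l2} and the bound
$\|H\|_1\lesssim n^d$ give the estimate for $F_2$.
\end{proof}

We can now establish \eqref{e5}. Let $f$ be bounded with compact
support, let $\lambda>0$, and let $G=\{\mathcal C_nf>\lambda\}$.
This is a bounded open set. As $H^\xi f(x)$ is continuous in $\xi$
and in $x$, there is a Borel mapping $\xi\colon G\to\mathbb Q^d$
with $|H^{\xi(x)}f(x)|>\lambda$. By Lemmas~\ref{l3} and~\ref{l4},
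$$
\lambda<|H^{\xi(x)}f(x)|\leq F_1(x)+Cn^mF_2(x),\qquad x\in G'.
$$
Hence
$$
\lambda(|G|/2)^{1/p}\lesssim n^m(\log n)^d\|f\|_p.
$$
Since $\mathcal C_nf\leq|H|*|f|$, this weak type estimate extends
to all $f\in L^p$. It holds for every $p\in(1,\infty)$, so the
Marcinkiewicz interpolation theorem yields \eqref{e5}.
Theorem~\ref{t1} is proved.

\section{Proofs of Theorems 2 and 3}\label{s4}

Theorem~\ref{t2} rests on the fact that, for bounded functions of
two variables, $S_N^*f$ exceeds a fixed multiple of $\log N$ only
on a set whose measure tends to zero. Here we need Hunt's
exponential estimate \cite{Hu}. There are absolute constants
$c,C>0$ such that, for $|g|\leq1$ on $\mathbb T$,
\begin{equation}\label{e9}
\int_{\mathbb T}\exp\Big(c\sup_{k_1\leq k_2}
\Big|\sum_{k=k_1}^{k_2}\widehat g(k)e^{iky}\Big|\Big)dy\leq C.
\end{equation}

\begin{lemma}\label{l5}
There is an absolute constant $A$ with the following property. If
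$n=L^2$ for an integer $L\geq2$, and $|f|\leq1$ on $\mathbb T^2$,
then
$$
|\{S_{2^n}^*f>An\}|\lesssim n^{-1/2}.
$$
\end{lemma}

\begin{proof}
By \eqref{e4}, it suffices to estimate the measure of
$G=\{\mathcal C_nf>An\}$ for a Borel function $f$ with $|f|\leq1$
supported in $[-2\pi,2\pi]^2$. Note that $G\subseteq[-8,8]^2$.
Choose $\xi(x)$ with $|H^{\xi(x)}f(x)|>An$ on $G$, and apply
Lemma~\ref{l4} with $p=2$.

\textit{Step 1: reduction to monotone paths.} For $1\leq s\leq L$
let
$$
J_s=\{(s-1)L+1,\ldots,sL\},\qquad B_s=\sum_{r\in J_s}h_r.
$$
The sets $J_s\times J_t$ will be called blocks. Fix $x\in G'$ and
split the sum $H^{\xi(x)}f(x)=\sum_jh_j^{\xi(x)}f(x)$ into blocks.

The blocks disjoint from $U(x)$ contribute at most $F_1(x)$. For a
given $s$, the blocks contained in $U(x)$ are those with $t$ not
less than some $t(s)$. If there are any, the sum of their kernels
is $H_j-H_{j'}$, or $H_j$ when $s=L$, with $j,j'\in U(x)$. So the
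blocks contained in $U(x)$ contribute at most $2LF_2(x)$.

Call the remaining blocks mixed. Since $U(x)$ is increasing, no two
mixed blocks $(s,t)$ and $(s',t')$ satisfy $s<s'$ and $t<t'$. For
each $t$ select the mixed block with the least $s$, if there is
one. The selected blocks form the graph of a non-increasing
function $s=s(t)$ defined on a subset of $[L]$. Let $\mathfrak P$
be the family of all such graphs. A graph is determined by its
domain and its multiset of values, so $\mathfrak P$ has at most
$2^L4^L=8^L$ members.

The other mixed blocks have distinct first indices. Indeed, suppose
that $(s,t)$ and $(s,t')$ are among them, with $t<t'$. Then there
is a mixed block $(s_0,t)$ with $s_0<s$, and it cannot coexist with
$(s,t')$. So these blocks form a graph of the same kind, with the
two variables interchanged.

Define
\begin{align*}
Y_t(y_1,y_2)&=\sup_{\zeta\in\mathbb R}
\Big|\int f(y_1,y_2-v)B_t(v)e^{i\zeta v}dv\Big|,\\
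Z_{st}(x)&=\frac1{\|B_s\|_1}\int Y_t(x_1-u,x_2)|B_s(u)|\,du,\\
Z(x)&=\max_{P\in\mathfrak P}\sum_{(s,t)\in P}Z_{st}(x).
\end{align*}
Let $\widetilde Z$ be defined in the same way with the variables
interchanged. Since $\|B_s\|_1\lesssim L$, the block $(s,t)$
contributes at most $CLZ_{st}(x)$. We arrive at
\begin{equation}\label{e10}
An<F_1(x)+2LF_2(x)+CL\big(Z(x)+\widetilde Z(x)\big),
\qquad x\in G'.
\end{equation}

\textit{Step 2: the estimate of $Z$.} Fix $x_1$ and write
$Z_{st}(y)=Z_{st}(x_1,y)$. We claim that
\begin{equation}\label{e11}
|Z_{st}(y)-Z_{st}(y')|\lesssim2^{tL}|y-y'|,\qquad
\frac1{|I|}\int_Ie^{cZ_{st}(y)}dy\leq C
\end{equation}
for every interval $I$ of length $2^{-(t-1)L}$, with absolute
constants $c,C>0$. As $Z_{st}$ is an average of the functions
$Y_t(y_1,\cdot)$, by convexity it is enough to check \eqref{e11}
for these.

For the first bound, write the integral defining $Y_t$, up to a
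unimodular factor, as $\int f(y_1,v)e^{-i\zeta v}B_t(y-v)\,dv$, and
use $\|B_t'\|_1\lesssim2^{tL}$. For the second, a dilation reduces
us to $t=1$ and $|I|=1$. Let $g$ be a $2\pi$-periodic function with
$|g|\leq1$ that coincides with $f(y_1,\cdot)$ on $3I$. For $y\in I$
the integral defining $Y_1$ equals
$$
\sum_k\widehat g(k)\widehat{B_1}(k-\zeta)e^{iky}.
$$
By Abel summation and \eqref{e3}, this is at most a constant times
the supremum in \eqref{e9}. The claim follows.

Let $z_{st}$ be the step function equal, on each dyadic interval of
length $2^{-tL}$, to the infimum of $Z_{st}$ on that interval. Then
$z_{st}\leq Z_{st}\leq z_{st}+C$. Fix $P\in\mathfrak P$. If
$(s,t)\in P$ has the largest $t$, then all the other functions
$z_{s't'}$, $(s',t')\in P$, are constant on dyadic intervals of
length $2^{-(t-1)L}$. So \eqref{e11} allows us to integrate out the
factors $e^{cz_{st}}$ one at a time, in decreasing order of $t$.
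This gives
$$
\int_{-8}^8\exp\Big(c\sum_{(s,t)\in P}Z_{st}(y)\Big)dy\leq C_1^L.
$$
Summing over $P$ and integrating in $x_1$, we get
$\int_{[-8,8]^2}e^{cZ}\leq C_2^L$. Hence, for an absolute constant
$A_0$, the inequality $Z>A_0L$ holds on a subset of $[-8,8]^2$ of
measure at most $e^{-L}$. The same is true of $\widetilde Z$.

Take $A=3+2CA_0$, with $C$ from \eqref{e10}. At each point of $G'$,
one of the inequalities $F_1>n$, $F_2>L$, $Z>A_0L$,
$\widetilde Z>A_0L$ must hold. By Chebyshev's inequality,
$$
|G|\leq2|G'|\lesssim n^{-2}+n^{-1}(\log n)^4+e^{-L}
\lesssim n^{-1/2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By symmetry, it suffices to consider $\nu_1\leq\nu_2$. Put
$n_l=4^l$ and $N_l=2^{n_l}$. Let $W_l$ be the de la Vall\'ee
Poussin mean in the second variable which has degree at most
$N_{l-1}$ and preserves frequencies up to $N_{l-1}/2$. Then
$r_l=f-W_lf$ satisfies
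$$
\|r_l\|_\infty\lesssim\omega(f,1/N_{l-1})=o(1/n_l).
$$
By Lemma~\ref{l5}, $S_{N_l}^*r_l\leq An_l\|r_l\|_\infty$ outside a
set of measure $O(2^{-l})$. The Borel--Cantelli lemma shows that
$S_{N_l}^*r_l\to0$ almost everywhere.

Let $N_{l-1}<\nu_2\leq N_l$, and let $S'_{\nu_1}$ be the partial
sum in the first variable only. Then
$S_\nu W_lf=W_lS'_{\nu_1}f$. Since the norm of $W_l$ on
$C(\mathbb T^2)$ is at most $3$,
$$
|S_\nu f-f|\leq S_{N_l}^*r_l+3\|S'_{\nu_1}f-f\|_\infty
+\|r_l\|_\infty.
$$
By Lebesgue's inequality, the middle term is
$O(\omega(f,1/\nu_1)\log\nu_1)$, which tends to zero as
$\nu_1\to\infty$. Thus $S_\nu f\to f$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We combine Fefferman's functions with the classical polynomials of
Fej\'er. Let $\lambda_k=2^{2^k}$. On $\mathbb T^{2m}$ take the
product of $m$ copies of $f_{\lambda_k}$ in separate pairs of
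variables, and let $\Phi_k$ be its de la Vall\'ee Poussin mean
$V_{3\lambda_k}$. The polynomials $\Phi_k$ are uniformly bounded
and have degree at most $6\lambda_k$. By \eqref{e1}, for large $k$
and every $x\in[1,2]^{2m}$ there is a $\nu$, with all coordinates
at least $\lambda_k/2$, such that
$$
|S_\nu\Phi_k(x)|\gtrsim2^{mk}.
$$

The polynomials $P_k(y)=\sum_{s=1}^ks^{-1}\sin sy$ are also
uniformly bounded. On the other hand,
$|\sum_{s=1}^ks^{-1}e^{-isy}|\gtrsim\log k$ for $|y|\leq1/k$. Put
$y_k=1+1/2+\ldots+1/k$ and
$$
f(x,y)=\sum_{k\geq3}\frac{2^{-mk}}{\log k}\,
\Phi_k(x)e^{i\lambda_ky}P_k(y-y_k).
$$
The frequencies in $y$ of the $k$th term lie in
$[\lambda_k-k,\lambda_k+k]$, and these intervals are disjoint.
Hence, if $x\in[1,2]^{2m}$ and $y$ is within $1/k$ of $y_k$ on the
circle, then
$$
|S_{(\nu,\lambda_k)}f(x,y)-S_{(\nu,\lambda_k-k-1)}f(x,y)|\gtrsim1.
$$
Since the harmonic series diverges, every $y$ has this property for
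infinitely many $k$. So the Fourier series diverges on
$[1,2]^{2m}\times\mathbb T$.

Finally, Bernstein's inequality gives
$$
\omega(f,\delta)\lesssim\sum_k\frac{2^{-mk}}{\log k}
\min(1,\lambda_k\delta).
$$
The terms with $\lambda_k<\delta^{-1/2}$ add up to
$O(\delta^{1/2})$. The sum of the others is at most a constant
times $2^{-mk}/\log k$ for the first remaining $k$, and for this
$k$ we have $2^k\asymp\log(1/\delta)$. This is the required bound.
\end{proof}

\quad

\textsc{Remarks.} 1. It is shown in \cite{Le} that, for $d\geq3$,
phases $(a(x),b(y))$ with a space-filling mapping $a$ can give
much faster growth of the norms in the Wiener algebra than any
smooth phase. One might expect such phases to improve on
Fefferman's example in odd dimensions. Theorem~\ref{t1} shows that
no function can do so by more than a power of $\log\log N$.

2. The proof of Theorem~\ref{t1} does not use Carleson's theorem.
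For odd $d$, removing the factor $(\log\log N)^d$ would imply the
Carleson--Hunt theorem, as one sees by multiplying the product of
$m$ Fefferman functions by an arbitrary function of the last
variable. We do not know whether this factor can be removed. In
particular, we do not know whether \eqref{e2} with $\alpha=d-1$
suffices for odd $d\geq3$.

3. The exact condition on the modulus of continuity remains unknown
for $d\geq3$. Theorems~\ref{t2} and~\ref{t3} suggest that it is
$o((\log1/\delta)^{-m})$ for $d=2m$, and that a triple logarithm
must be added for $d=2m+1$.

\begin{thebibliography}{99}

\bibitem{BN} M. Bakhbukh and E. M. Nikishin, \emph{The convergence
of the double Fourier series of continuous functions}, Sibirsk.
Mat. Zh. 14 (1973), 1189--1199.

\bibitem{Ba} A. N. Bakhvalov, \emph{Divergence everywhere of the
Fourier series of continuous functions of several variables}, Sb.
Math. 188 (1997), 1153--1170.

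\bibitem{BS} J.-D. Boissonnat, M. Sharir, B. Tagansky and
M. Yvinec, \emph{Voronoi diagrams in higher dimensions under
certain polyhedral distance functions}, Discrete Comput. Geom. 19
(1998), 485--519.

\bibitem{Ca} L. Carleson, \emph{On convergence and growth of
partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

\bibitem{Dy} M. I. Dyachenko, \emph{Some problems in the theory of
multiple trigonometric series}, Russian Math. Surveys 47 (1992),
no.~5, 103--171.

\bibitem{F1} C. Fefferman, \emph{On the divergence of multiple
Fourier series}, Bull. Amer. Math. Soc. 77 (1971), 191--195.

\bibitem{F2} C. Fefferman, \emph{Pointwise convergence of Fourier
series}, Ann. of Math. 98 (1973), 551--571.

\bibitem{Gr} L. Grafakos, \emph{Classical Fourier Analysis}, 3rd
ed., Springer, New York, 2014.

\bibitem{Hu} R. A. Hunt, \emph{On the convergence of Fourier
series}, in: Orthogonal Expansions and their Continuous Analogues,
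Southern Illinois Univ. Press, Carbondale, 1968, 235--255.

\bibitem{Ka} S. Kaczmarz, \emph{Zur Theorie der Fourierschen
Doppelreihen}, Studia Math. 2 (1930), 91--96.

\bibitem{KL} G. A. Karagulyan and M. T. Lacey, \emph{On logarithmic
bounds of maximal sparse operators}, Math. Z. 294 (2020),
1271--1281.

\bibitem{Le} V. Lebedev, \emph{Quantitative aspects of the
Beurling--Helson theorem: Phase functions of a special form},
arXiv:1611.01739 (2016).

\bibitem{LW} L. H. Loomis and H. Whitney, \emph{An inequality
related to the isoperimetric inequality}, Bull. Amer. Math. Soc. 55
(1949), 961--962.

\bibitem{Ni} E. M. Nikishin, \emph{Weyl multipliers for multiple
Fourier series}, Mat. Sb. 89 (1972), 340--348.

\bibitem{Os} K. I. Oskolkov, \emph{An estimate of the rate of
approximation of a continuous function and its conjugate by Fourier
sums on a set of full measure}, Izv. Akad. Nauk SSSR Ser. Mat. 38
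(1974), 1393--1407.

\bibitem{Sj} P. Sj\"olin, \emph{Convergence almost everywhere of
certain singular integrals and multiple Fourier series}, Ark. Mat.
9 (1971), 65--90.

\end{thebibliography}

\end{document}
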